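\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\bbox{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\vare}{\varepsilon}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\adj}{\operatorname{adj}}
\def\LL{,\ldots,}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }

\title{Interval graphs, circle graphs and the Erd\H{o}s-Hajnal property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hereditary class of graphs has the Erd\H{o}s-Hajnal property if its members have cliques or stable sets of polynomial size. What must a class without this property contain? We prove that, up to complementation, it contains all interval graphs or all circle graphs, and it also contains all split graphs or all complements of bipartite graphs. This strengthens the theorem of Nguyen, Scott and Seymour that classes of bounded VC-dimension have the property.

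It follows that every split permutation graph satisfies the Erd\H{o}s-Hajnal conjecture and the Fox-Sudakov conjecture. These include prime graphs $H$ such that both $H$ and its complement have arbitrarily large minimum degree. It also follows that excluding any unit interval graph together with its complement forces a clique or stable set of polynomial size.
\end{abstract}

\section{Introduction}

Graphs are finite and simple. We write $|G|$ for the number of vertices of $G$, $\overline{G}$ for its complement, $N(v)$ for the set of neighbours of $v$, and $[n]$ for $\{1\LL n\}$. A graph {\em contains} $H$ if some induced subgraph is isomorphic to $H$, and otherwise it is {\em $H$-free}. A class is {\em hereditary} if it is closed under isomorphism and taking induced subgraphs, and {\em proper} if it omits some graph. A set $X\subseteq V(G)$ is {\em $\vare$-restricted} if $G[X]$ or $\overline{G}[X]$ has maximum degree at most $\vare|X|$. R\"odl~\cite{rodl} proved the following (see~\cite{strengthen} for this form of it):

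\begin{thm}\label{rodl}
For each proper hereditary class $\CC$ and each $\vare>0$ there is some $\delta>0$ such that every $G\in\CC$ has an $\vare$-restricted set of size at least $\delta|G|$.
\end{thm}

Fox and Sudakov~\cite{fs} conjectured that $\delta$ can be taken to be a power of $\vare$. Say that a class has the {\em Erd\H{o}s-Hajnal property} if, for some $c>0$, each member $G$ has a clique or stable set of size at least $|G|^c$. The motivation of Fox and Sudakov was the following, from~\cite{eh}:

\begin{thm}\label{ehconj}
{\bf Conjecture:} For every graph $H$, the class of $H$-free graphs has the Erd\H{o}s-Hajnal property.
\end{thm}

Fox, Nguyen, Scott and Seymour~\cite{fnss} proved the Fox-Sudakov conjecture for $P_4$-free graphs. They also introduced a counting version of it, being ``viral'', and established that for every graph built by substitution from graphs with at most four vertices. Buci\'c, Fox and Pham~\cite{bfp} then showed that every $H$ satisfying \ref{ehconj} is viral, and that a hereditary class has the Erd\H{o}s-Hajnal property if and only if \ref{rodl} holds for it with $\delta$ polynomial in $\vare$. So all these questions come down to deciding which classes have the Erd\H{o}s-Hajnal property.

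By a theorem of Alon, Pach and Solymosi~\cite{aps}, in \ref{ehconj} it is enough to consider {\em prime} graphs, those that cannot be built from smaller ones by substitution. The prime graphs known to satisfy \ref{ehconj} include the bull~\cite{bull}, $C_5$~\cite{c5}, $P_5$~\cite{nss7}, an infinite family found in~\cite{nss4}, and some six-vertex graphs~\cite{hjz,tn}. Very recently all paths were added to the list~\cite{hzz,nguyen}, with two related families~\cite{nguyen}. In each of these cases, $H$ or $\overline{H}$ has a vertex of degree at most two.

There is also a general theorem about classes. Nguyen, Scott and Seymour~\cite{nss6} proved that classes of bounded VC-dimension have the Erd\H{o}s-Hajnal property. Equivalently, a hereditary class without the property contains all bipartite graphs, all their complements, or all split graphs. (A graph is {\em split} if its vertex set is the union of a clique and a stable set.) But each of those three classes has the property for trivial reasons, and the theorem says nothing about a class that includes one of them. We will show that a class without the property must also contain graphs of a quite different kind.

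Take finitely many closed real intervals with distinct ends. Any two of them are disjoint, or {\em nested} (one includes the other), or else they {\em cross}. Joining two intervals when they intersect gives an {\em interval graph}, and joining them when they cross gives a {\em circle graph}. Let $\overline{\CC}$ be the class of complements of members of $\CC$. Our main result is:

\begin{thm}\label{main}
Let $\CC$ be a hereditary class that does not have the Erd\H{o}s-Hajnal property. Then one of $\CC,\overline{\CC}$ satisfies both of the following:
\begin{itemize}
\item it contains all interval graphs, or it contains all circle graphs; and
\item it contains all split graphs, or it contains all complements of bipartite graphs.
\end{itemize}
\end{thm}

The second bullet by itself is the theorem of~\cite{nss6}. The first gives new cases of \ref{ehconj}. A {\em permutation graph} is a graph whose edges are the inversions of a permutation. Permutation graphs are circle graphs, split permutation graphs are interval graphs, and the complement of a split permutation graph is a split permutation graph (see~\cite{golumbic}). So \ref{main} and~\cite{bfp} give:

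\begin{thm}\label{splitperm}
Every split permutation graph satisfies \ref{ehconj}, and hence is viral and satisfies the Fox-Sudakov conjecture.
\end{thm}

Both $P_4$ and the bull are split permutation graphs. In the last section we exhibit prime ones such that $H$ and $\overline{H}$ both have arbitrarily large minimum degree. As far as we know, \ref{ehconj} had not been proved for any such family.

Chudnovsky~\cite{survey} proposed a weakening of \ref{ehconj} in which both $H$ and $\overline{H}$ are excluded. It is known when $H$ is a path~\cite{blt}, and more generally a forest~\cite{pure1}. Those proofs find two sets of linear size that are complete or anticomplete to each other, and such sets need not exist unless $H$ or $\overline{H}$ is a forest. From \ref{main} we have at once:

\begin{thm}\label{pairs}
Let each of $H_1,H_2$ be both an interval graph and a circle graph. Then the class of graphs that are both $H_1$-free and $\overline{H_2}$-free has the Erd\H{o}s-Hajnal property.
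\end{thm}

This applies to all unit interval graphs, since distinct intervals of equal length are never nested. In particular it applies to all powers of paths. We stress that \ref{main} does not decide \ref{ehconj}, even for all permutation graphs, and that the exponents it gives are extremely small.

The proof goes through a notion of Nguyen~\cite{nguyen}. Two disjoint nonempty sets $A,B$ of vertices form an {\em $\vare$-pure} pair if the number of edges between them is at most $\vare|A||B|$ or at least $(1-\vare)|A||B|$. A hereditary class $\CC$ is {\em pure} if there is an integer $d\ge1$ such that, for every integer $k\ge2$, every $G\in\CC$ with $|G|\ge k^d$ has $k$ disjoint sets of vertices, each of size at least $k^{-d}|G|$, every two of which form a $(1/k)$-pure pair. (Nguyen bounds degrees rather than densities, which only changes $d$.)

In section 2 we show that if $\CC$ is not pure, then some member of $\CC$ has a deep binary tree of vertex sets, in which one vertex divides many sets simultaneously and can be taken from a prescribed ancestor of those sets. In section 3 we associate an interval of levels with each such vertex, and use Ramsey theory to obtain the graphs in \ref{main}. In section 4 we show that proper pure classes have the Erd\H{o}s-Hajnal property. That section builds on arguments from~\cite{nss6} and~\cite{hzz}, as we explain there.

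\section{Splitting many sets with few vertices}

For $x>0$, a vertex $v$ {\em $x$-splits} a set $A\subseteq V(G)$ if both $A\cap N(v)$ and $A\setminus N(v)$ have size at least $x|A|$. We allow $v\in A$; note that $v\notin N(v)$. Let us say $G$ is {\em $(x,w)$-splittable} if the following holds. For every nonempty family $\mathcal{A}$ of disjoint subsets of $V(G)$, each of size at least $w$, and with union $S$ say, there exists $v\in S$ such that the members of $\mathcal{A}$ that $v$ $x$-splits have total size at least $x|S|$. It will be important that $x$ does not depend on $|\mathcal{A}|$, and that $v$ belongs to $S$.

\begin{thm}\label{splittable}
Let $\CC$ be a hereditary class that is not pure. For every integer $D\ge1$ there exist $x$ with $0<x\le1/4$, and a non-null graph $G\in\CC$, such that $G$ is $(x,x^D|G|)$-splittable.
\end{thm}
\Proof
Let $d=8D+4$. There exist $k\ge2$ and $G\in\CC$ with $|G|\ge k^d$, such that no $k$ disjoint sets of size at least $k^{-d}|G|$ are pairwise $(1/k)$-pure. Let $x=k^{-8}$ and $\eta=k^{-4}$.

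Let $\mathcal{A}$ be a nonempty family of disjoint sets, with union $S$, each of size at least $x^D|G|=k^{4-d}|G|\ge k^4$. Divide each $A\in\mathcal{A}$ into $k^3$ {\em parts}, as equally as possible. Each part of $A$ has size at least $\eta|A|\ge k^{-d}|G|$ and at most $2k^{-3}|A|$. A vertex that $\eta$-splits a part of $A$ also $x$-splits $A$. So we may suppose, for a contradiction, that for each $v\in S$ the parts that $v$ $\eta$-splits have total size less than $k^{-7}|S|$.

Choose parts $P_1\LL P_k$ independently at random, with probabilities proportional to their sizes. The probability that two of them are equal is at most $\binom{k}{2}2k^{-3}<1/2$. For $i\ne j$, the expected proportion of vertices in $P_i$ that $\eta$-split $P_j$ is less than $k^{-7}$, and so this proportion exceeds $\eta$ with probability at most $k^{-3}$. Hence we can choose $P_1\LL P_k$ distinct, such that all these proportions are at most $\eta$.

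Let $i\ne j$, and let there be $p|P_i||P_j|$ edges between $P_i,P_j$. Choose $a,a'\in P_i$ and $b,b'\in P_j$ uniformly and independently. Exactly one of $ab,ab'$ is an edge with probability at most $\eta+2\eta$, as we see by considering whether $a$ $\eta$-splits $P_j$. The same holds for $ab',a'b'$. Since exactly one of $ab,a'b'$ is an edge with probability $2p(1-p)$, it follows that
$$\min(p,1-p)\le 2p(1-p)\le 6\eta\le 1/k.$$
Thus $P_1\LL P_k$ are pairwise $(1/k)$-pure, a contradiction. This proves \ref{splittable}.~\bbox

A vertex $v$ {\em separates} two sets if one is included in $N(v)$ and the other is disjoint from $N(v)$.

\begin{thm}\label{refine}
Let $G$ be $(x,w)$-splittable, where $w>0$, and let $0<\rho\le x\le 1/4$. Let $\mathcal{A}$ be a family of disjoint subsets of $V(G)$, each of size at least $w/\rho$, with union $S$. Then there is a set $C\subseteq S$ with $|C|\le\rho^{-4}$, and a partition of each $A\in\mathcal{A}$ into ``pieces'' of size at least $\rho^2|A|$, such that:
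\begin{itemize}
\item every two pieces of the same member of $\mathcal{A}$ are separated by a vertex in $C$; and
\item the big pieces have total size at most $\rho|S|$, where a piece of $A$ is {\em big} if its size exceeds $\rho|A|$.
\end{itemize}
\end{thm}
\Proof
Start with $C=\emptyset$, and with each $A\in\mathcal{A}$ forming a single piece. Suppose that at some stage the big pieces have total size more than $\rho|S|$. Each has size at least $w$, so some $v\in S$ $x$-splits big pieces of total size at least $x\rho|S|\ge\rho^2|S|$. Add $v$ to $C$, and replace each big piece $P$ that $v$ $x$-splits by $P\cap N(v)$ and $P\setminus N(v)$. The new pieces of $A$ have size at least $x\rho|A|\ge\rho^2|A|$, and the first bullet remains true.

Let $n_A$ be the current number of pieces of $A$. The sum $\sum_{A\in\mathcal{A}}n_A|A|$ never exceeds $\rho^{-2}|S|$, and it grows by at least $\rho^2|S|$ at each step. So the process stops after at most $\rho^{-4}$ steps. This proves \ref{refine}.~\bbox

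Now we build the tree. For a binary string $\sigma$, we denote its initial segment of length $i$ by $\sigma|i$.

\begin{thm}\label{tree}
Let $R\ge1$ be an integer, and for each $j\in[R]$ let $p(j)$ be an integer with $0\le p(j)<j$. Let $0<x\le1/4$, and let $G$ be a non-null $(x,x^{6^R}|G|)$-splittable graph. Then there exist
\begin{itemize}
\item a nonempty set $A_\sigma\subseteq V(G)$, for each binary string $\sigma$ of length at most $R$, and
\item a vertex $u_j(\tau)\in A_\tau$, for each $j\in[R]$ and each binary string $\tau$ of length $p(j)$,
\end{itemize}
such that for each $j\in[R]$ and each $\sigma$ of length $j-1$, the vertex $u=u_j(\sigma|p(j))$ satisfies
$$A_{\sigma1}\subseteq A_\sigma\cap N(u)\quad\text{and}\quad A_{\sigma0}\subseteq A_\sigma\setminus N(u).$$
\end{thm}
\Proof
For $0\le j\le R$ let $\rho_j=x^{6^{R-j}}$. Thus $\rho_{j-1}=\rho_j^6$, and $(\rho_1\cdots\rho_R)^2\ge x^{6^R}$.

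We first define partitions $\mathcal{P}_0\LL\mathcal{P}_R$ of $V(G)$, each refining the one before, such that the members of $\mathcal{P}_j$ have size at least $(\rho_1\cdots\rho_j)^2|G|$. Let $\mathcal{P}_0=\{V(G)\}$. Given $\mathcal{P}_0\LL\mathcal{P}_{j-1}$, for each $S\in\mathcal{P}_{p(j)}$ apply \ref{refine}, with $\rho=\rho_j$, to the family of members of $\mathcal{P}_{j-1}$ included in $S$. (They have size at least $x^{6^R}|G|/\rho_j$, as required.) Let $C(j,S)\subseteq S$ be the resulting set, and let $\mathcal{P}_j$ consist of all the pieces obtained, over all $S$.

Next we work backwards, choosing one vertex from each $C(j,S)$.
\\
\\
(1) {\em There are subfamilies $\mathcal{Q}_j\subseteq\mathcal{P}_j$ of total size at least $4\rho_j|G|$ for $0\le j\le R$, and vertices $u(j,S)\in S$ for $j\in[R]$ and $S\in\mathcal{P}_{p(j)}$, with the following property. If $A\in\mathcal{Q}_{j-1}$ and $A\subseteq S\in\mathcal{P}_{p(j)}$, then $A$ includes two members of $\mathcal{Q}_j$ that are separated by $u(j,S)$.}
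\\
\\
Let $\mathcal{Q}_R=\mathcal{P}_R$, and suppose that $\mathcal{Q}_j$ has been chosen, where $j\ge1$. Call $A\in\mathcal{P}_{j-1}$ {\em rich} if it includes at least two members of $\mathcal{Q}_j$. Consider the members of $\mathcal{Q}_j$ that do not lie in rich sets. Those that are big have total size at most $\rho_j|G|$. So do the others, since each $A\in\mathcal{P}_{j-1}$ that is not rich contributes at most $\rho_j|A|$. Hence the rich sets have total size at least $2\rho_j|G|$.

Let $S\in\mathcal{P}_{p(j)}$. To each rich $A\subseteq S$, assign a vertex of $C(j,S)$ that separates two members of $\mathcal{Q}_j$ included in $A$. Choose $u(j,S)$ such that the sets to which it is assigned have maximum total size. (If $S$ includes no rich set, choose $u(j,S)\in S$ arbitrarily.) Let $\mathcal{Q}_{j-1}$ consist of these sets, over all $S$. Since $|C(j,S)|\le\rho_j^{-4}$, their total size is at least $2\rho_j^5|G|\ge4\rho_{j-1}|G|$. This proves (1).

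\bigskip

In particular $\mathcal{Q}_0=\{V(G)\}$. We define $A_\sigma\in\mathcal{Q}_j$, for $\sigma$ of length $j$, by induction on $j$, starting from $V(G)$. Having done so for all lengths less than $j$, let $u_j(\tau)=u(j,A_\tau)$ for each $\tau$ of length $p(j)$. If $\sigma$ has length $j-1$, then $A_\sigma\subseteq A_{\sigma|p(j)}$, and so (1) provides $A_{\sigma0},A_{\sigma1}\in\mathcal{Q}_j$ as required. This proves \ref{tree}.~\bbox

\section{Finding interval graphs and circle graphs}

In \ref{tree} we know whether $u_i(\sigma|p(i))$ is adjacent to $u_j(\sigma|p(j))$ whenever $i\le p(j)$, and indeed we can decide it by our choice of $\sigma$. We have no information about the other pairs, and their adjacency may change when we change $\sigma$. To deal with this we use the Graham-Rothschild theorem.

Let $\Sigma$ be a nonempty finite set. A {\em $k$-parameter word} over $\Sigma$ is a word in the alphabet $\Sigma\cup\{\lambda_1\LL\lambda_k\}$ in which each $\lambda_i$ occurs, with the first occurrences of $\lambda_1\LL\lambda_k$ in this order. If $W$ is an $n$-parameter word and $U$ is a word of length $n$, then $W(U)$ is obtained from $W$ by replacing each $\lambda_i$ with the $i$th letter of $U$. Graham and Rothschild~\cite{gr} proved:

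\begin{thm}\label{gr}
For each $\Sigma$ and all integers $n\ge k\ge1$ and $q\ge1$, there exists $N$ with the following property. For every $q$-colouring of the $k$-parameter words of length $N$ over $\Sigma$, there is an $n$-parameter word $W$ of length $N$ such that the words $W(U)$, for all $k$-parameter words $U$ of length $n$, have the same colour.
\end{thm}

The next consequence will be used twice.

\begin{thm}\label{unions}
For all integers $f,n,q\ge2$ there exists $N$ with the following property. For every $q$-colouring of the ordered pairs of subsets of $[N]$, there are disjoint nonempty sets $P_1\LL P_f,Z_1\LL Z_n\subseteq[N]$ such that the pairs
$$\Big(P_i\cup\bigcup_{j\in J}Z_j,\ \ P_{i'}\cup\bigcup_{j\in J'}Z_j\Big),$$
for $1\le i<i'\le f$ and $J,J'\subseteq[n]$ with $J\cap J'\ne\emptyset$, all have the same colour.
\end{thm}
\Proof
A $k$-parameter word of length $N$ over $\{0\}$ is the same thing as a sequence of $k$ disjoint nonempty subsets of $[N]$ with increasing minima. Give such a sequence $(Y_1,Y_2,Y_3)$ the colour of the pair $(Y_1\cup Y_3,Y_2\cup Y_3)$, and let $(P_1\LL P_f,Z_1\LL Z_n)$ be the $(f+n)$-parameter word given by \ref{gr}. If $(X,X')$ is one of the displayed pairs, then $X\setminus X'$, $X'\setminus X$ and $X\cap X'$ are disjoint nonempty unions of these sets, with increasing minima. This proves \ref{unions}.~\bbox

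Let $\adj(u,v)=1$ if $u,v$ are adjacent, and $\adj(u,v)=0$ otherwise. An {\em $n$-system} is a set of $n$ closed intervals whose ends are $1\LL2n$. A set $K\subseteq V(G)$ is {\em shattered} if for each $X\subseteq K$ there exists $a\in V(G)\setminus K$ with $N(a)\cap K=X$.

\begin{thm}\label{canonical}
Let $\CC$ be a hereditary class that is not pure, and let $n\ge2$. There exist $G\in\CC$ and $\gamma,\nu\in\{0,1\}$ such that:
\begin{itemize}
\item for every $n$-system $\mathcal{I}$ there are distinct vertices $v_I\;(I\in\mathcal{I})$ of $G$ such that $\adj(v_I,v_J)$ equals $\gamma$ if $I,J$ cross, equals $\nu$ if $I,J$ are nested, and equals $1-\gamma$ if $I,J$ are disjoint; and
\item $G$ has a shattered set of size $n-1$, which is a clique if $\gamma=1$ and is stable if $\gamma=0$.
\end{itemize}
\end{thm}
\Proof
Let $N$ satisfy \ref{gr} with $\Sigma=\{0,1\}$, $k=q=4$, and $2n$ in place of $n$. List the pairs $(l,r)$ with $1\le l<r\le N$ as $(l_1,r_1)\LL(l_R,r_R)$, where $r_1\le\cdots\le r_R$. Let $p(j)$ be the number of $i$ with $r_i\le l_j$; so $p(j)<j$. By \ref{splittable} there is a graph $G\in\CC$ to which \ref{tree} applies. Let $A_\sigma$ and $u_j(\tau)$ be as in \ref{tree}.

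For $s\in\{0,1\}^N$, let $\sigma\in\{0,1\}^R$ be the string whose $j$th letter is $s_{r_j}$. Choose $a(s)\in A_\sigma$, and define $u(l_j,r_j,s)=u_j(\sigma|p(j))$ for each $j\in[R]$.
\\
\\
(1) {\em The vertex $u(l,r,s)$ depends only on $l,r$ and $s_1\LL s_l$. For fixed $s$, the vertices $u(l,r,s)$ are all distinct; $\adj(u(l,r,s),a(s))=s_r$; and if $r\le l'$ then $\adj(u(l,r,s),u(l',r',s))=s_r$.}
\\
\\
The first assertion follows from the definition of $p$. Fix $s$, and write $u_j$ for $u_j(\sigma|p(j))$. By \ref{tree}, $\adj(u_i,v)=s_{r_i}$ for all $v\in A_{\sigma|i}$. This applies to $v=a(s)$. It also applies to $v=u_j$ when $r_i\le l_j$, because then $i\le p(j)$ and $u_j\in A_{\sigma|p(j)}\subseteq A_{\sigma|i}$. Finally, if $i<j$ then $\adj(u_i,\cdot)$ is constant on $A_{\sigma|(j-1)}$ and $\adj(u_j,\cdot)$ is not, and so $u_i\ne u_j$. This proves (1).

\bigskip

Given a $4$-parameter word of length $N$, let $b<b'<e<e'$ be the positions where its parameters first occur, and let $s$ be obtained from it by setting all four parameters to $0$. Give it the colour
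$$\Big(\adj\big(u(b,e,s),u(b',e',s)\big),\ \adj\big(u(b,e',s),u(b',e,s)\big)\Big).$$
Let $W$ be a $2n$-parameter word as in \ref{gr}, and let $(\gamma,\nu)$ be the common colour. Let $t_1<\cdots<t_{2n}$ be the positions where the parameters of $W$ first occur.

Let $\mathcal{I}$ be an $n$-system, and let $z\in\{0,1\}^{2n}$ be any string with $z_l=0$ for every left end $l$ of an interval in $\mathcal{I}$. Let $s=W(z)$, and for each $I=[l,r]\in\mathcal{I}$ let $v_I=u(t_l,t_r,s)$. These vertices are distinct by (1).
\\
\\
(2) {\em Let $I=[l,r]$ and $J=[l',r']$ belong to $\mathcal{I}$, with $l<l'$. Then $\adj(v_I,v_J)$ equals $z_r$ if $I,J$ are disjoint, $\gamma$ if they cross, and $\nu$ if they are nested.}
\\
\\
If $r<l'$ this follows from (1), since $s_{t_r}=z_r$. So we assume that $l<l'<\min(r,r')$. Let $U$ be obtained from $z$ by putting $\lambda_1\LL\lambda_4$ in the positions $l,l',\min(r,r'),\max(r,r')$ respectively. Let $s'$ be obtained from $W(U)$ by setting its four parameters to $0$. Since $z_l=z_{l'}=0$, the strings $s,s'$ can differ only in positions where $W$ has $\lambda_r$ or $\lambda_{r'}$, and all such positions come after $t_{l'}$. By (1), $v_I=u(t_l,t_r,s')$ and $v_J=u(t_{l'},t_{r'},s')$. Since $W(U)$ has colour $(\gamma,\nu)$, this proves (2).

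\bigskip

Taking $z_r=1-\gamma$ for every right end $r$ gives the first bullet. For the second, let $\mathcal{I}$ consist of the intervals $[i,n+i]$ for $i\in[n]$, and write $v_i$ for $v_{[i,n+i]}$. These intervals pairwise cross, so $\adj(v_i,v_j)=\gamma$ for $i\ne j$. By (1), $v_1\LL v_n$ do not depend on $z_{n+1}\LL z_{2n}$, and $\adj(v_i,a(W(z)))=z_{n+i}$. Fix $z_{2n}=1-\gamma$, which ensures that $a(W(z))\notin\{v_1\LL v_{n-1}\}$. By varying $z_{n+1}\LL z_{2n-1}$ we see that $\{v_1\LL v_{n-1}\}$ is shattered. This proves \ref{canonical}.~\bbox

We deduce:

\begin{thm}\label{impure}
If $\CC$ is hereditary and not pure, then one of $\CC,\overline{\CC}$ satisfies both bullets of \ref{main}.
\end{thm}
\Proof
Some pair $(\gamma,\nu)$ arises in \ref{canonical} for infinitely many $n$. Replacing $G$ by $\overline{G}$ replaces $(\gamma,\nu)$ by $(1-\gamma,1-\nu)$, so we may assume that $\gamma=1$. Since $\CC$ is hereditary, it contains all interval graphs if $\nu=1$, and all circle graphs if $\nu=0$.

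Let $f\ge2$, and let $N$ satisfy \ref{unions} with $n=f+1$ and $q=2$. Some $G\in\CC$ has a shattered clique of size $N$, which we identify with $[N]$. For each $X\subseteq[N]$, choose a vertex $a_X\notin[N]$ whose set of neighbours in $[N]$ is $X$. Colour $(X,X')$ with $\adj(a_X,a_{X'})$, and apply \ref{unions}. Let $\kappa$ be the common colour, and choose $c_j\in Z_j$ for each $j\in[f]$. Given any $J_1\LL J_f\subseteq[f]$, let
$$X_i=P_i\cup Z_{f+1}\cup\bigcup_{j\in J_i}Z_j.$$
The vertices $a_{X_1}\LL a_{X_f}$ are distinct, and form a clique if $\kappa=1$ and a stable set if $\kappa=0$. Moreover, $a_{X_i}$ is adjacent to $c_j$ if and only if $j\in J_i$. So $\CC$ contains all complements of bipartite graphs with at most $f$ vertices, or all split graphs with at most $f$ vertices. One of these holds for infinitely many $f$. This proves \ref{impure}.~\bbox

\section{Cliques and stable sets in pure classes}

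In this section we prove:

\begin{thm}\label{pure}
Every proper hereditary class that is pure has the Erd\H{o}s-Hajnal property.
\end{thm}

A vertex $v\notin A$ is {\em mixed} on $A$ if it has both a neighbour and a non-neighbour in $A$. We begin with a form of the ``iterative sparsification'' of Nguyen, Scott and Seymour~\cite{nss4,nss6}.

\begin{thm}\label{sparsify}
Let $\mathcal{D}$ be a proper hereditary class, and let $b\ge1$. Suppose that for every integer $m\ge2$ and every non-null $G\in\mathcal{D}$, there exists $A\subseteq V(G)$ with $|A|\ge m^{-b}|G|$ such that either
\begin{itemize}
\item $A$ is $m^{-4}$-restricted; or
\item at most $2|G|/m$ vertices belong to $A$ or are mixed on $A$.
\end{itemize}
Then $\mathcal{D}$ has the Erd\H{o}s-Hajnal property.
\end{thm}
\Proof
Let $m_i=36^{2^i}$ for $i\ge0$. By \ref{rodl} there exists $t\ge b+1$ such that every $G\in\mathcal{D}$ has an $m_0^{-2}$-restricted set of size at least $m_0^{-t}|G|$. Let $c=1/(8t)$. It suffices to show that $\alpha(G)\omega(G)\ge|G|^c$ for all $G\in\mathcal{D}$, where $\alpha,\omega$ denote the sizes of the largest stable set and clique. Let $G$ be a smallest counterexample. Then $|G|\ge2$, so $\alpha(G)\omega(G)\ge2$, and hence $|G|^c>2$.
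\\
\\
(1) {\em For each $i\ge0$, $G$ has an $m_i^{-2}$-restricted set of size at least $m_i^{-t}|G|$.}
\\
\\
This holds for $i=0$. Let $S$ be such a set for $i$, write $m=m_i$, and suppose that there is no such set for $i+1$. We assume that $G[S]$ has maximum degree at most $m^{-2}|S|$; the other case is the same in the complement.

Let $Y\subseteq S$ with $|Y|\ge|S|/2$, and apply the hypothesis to $G[Y]$. We obtain $A\subseteq Y$ with $|A|\ge m^{-b-1}|S|\ge m^{-2t}|G|$. Since $m_{i+1}=m^2$, our supposition implies that $A$ is not $m^{-4}$-restricted, and so the second bullet holds. At most $m^{-2}|S|$ vertices of $Y$ are adjacent to all of $A$. Consequently all but at most $3|S|/m$ vertices of $Y$ lie outside $A$ and have no neighbour in $A$.

Start with $Y=S$, and repeatedly replace $Y$ by this set of vertices, for as long as $|Y|\ge|S|/2$. This yields at least $m/6\ge m^{1/2}$ disjoint sets $A$, each of size at least $m^{-2t}|G|$, with no edges between them. By the minimality of $G$,
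$$\alpha(G)\omega(G)\ge\sum_A\alpha(G[A])\omega(G[A])\ge m^{1/2-2tc}|G|^c\ge|G|^c,$$
a contradiction. This proves (1).

\bigskip

Choose $i$ minimum with $m_i\ge|G|^c$. Then $m_i\le|G|^{6c}$ (when $i=0$ this is because $|G|^c>2$). The set $S$ given by (1) therefore has size at least $|G|^{1-6ct}=|G|^{1/4}\ge|G|^{2c}$. It includes a clique or stable set of size at least
$$\frac{|S|}{m_i^{-2}|S|+1}\ge\frac{\min(|S|,m_i^2)}{2}\ge\frac{|G|^{2c}}{2}\ge|G|^c,$$
a contradiction. This proves \ref{sparsify}.~\bbox

For the rest of this section, fix a proper hereditary class $\CC$ that is pure, with exponent $d$. A set $\mathcal{F}$ of non-null graphs is {\em tame} if the class of members of $\CC$ that contain no graph in $\mathcal{F}$ has the Erd\H{o}s-Hajnal property. A graph $F$ is {\em tame} if $\{F\}$ is. Our goal is to show that every non-null graph is tame.

A {\em lift} of a graph $F$ is a graph with $2|F|+1$ vertices, namely an {\em apex} $c$ and two vertices $v^0,v^1$ for each $v\in V(F)$, such that:
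\begin{itemize}
\item for distinct $u,v\in V(F)$, each of $u^0v^0$ and $u^0v^1$ is an edge if and only if $uv\in E(F)$; and
\item the set of neighbours of $c$ is either $\{v^0:v\in V(F)\}$ or $\{v^1:v\in V(F)\}$.
\end{itemize}
There is no condition on the pairs $u^1v^1$ or $v^0v^1$. This is a relaxation of the ``two-labeled lifts'' of Huang, Zhou and Zhou~\cite{hzz}. The next proof follows an argument in~\cite{nss6}, which was adapted to lifts in~\cite{hzz}.

\begin{thm}\label{lifts}
If $\mathcal{F}$ is tame, then so is the set of all lifts of members of $\mathcal{F}$.
\end{thm}
\Proof
Let $\mathcal{D}$ be the class of members of $\CC$ that contain no such lift. We verify the hypothesis of \ref{sparsify}. Choose an integer $a\ge1$ such that every $J\in\CC$ containing no member of $\mathcal{F}$ has a clique or stable set of size at least $|J|^{1/a}$. For an integer $m\ge2$ let
$$r=(2m^4)^a,\qquad \ell=2mr,\qquad k=16\ell^3,$$
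and choose $b$ such that $2k^d\le m^b$ for all $m\ge2$. Let $G\in\mathcal{D}$ be non-null. If $|G|<k^d$ then a single vertex satisfies the first bullet of \ref{sparsify}, so we assume that $|G|\ge k^d$.
\\
\\
(1) {\em There are disjoint sets $B_1\LL B_\ell$ of the same size $w$, where $m^{-b}|G|\le w\le|G|/k$, and a graph $J$ on $[\ell]$, such that each vertex is in at most $w/(4\ell)$ wrong pairs. Here a pair $u\in B_i$, $v\in B_j$ with $i\ne j$ is {\em wrong} if exactly one of $uv\in E(G)$, $ij\in E(J)$ holds.}
\\
\\
Let $w'=\lceil k^{-d}|G|\rceil$. There are $k$ disjoint sets of size at least $w'$ that are pairwise $(1/k)$-pure, and in particular $w'\le|G|/k$. Keep $\ell$ of them, and let $J$ record which pairs are dense. By taking random subsets, we may shrink each to size exactly $w'$ so that there are at most $\binom{\ell}{2}w'^2/k$ wrong pairs in total. Then at most $8\ell^3w'/k=w'/2$ vertices are in more than $w'/(8\ell)$ wrong pairs. From each set choose $w=\lceil w'/2\rceil$ of the other vertices. This proves (1).

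\bigskip

We can greedily choose one vertex from each $B_i$ with no wrong pair among them, and so $J\in\CC$. If $J$ has a clique or stable set $I$ with $|I|\ge2m^4$, then in $G$ or $\overline{G}$ the set $\bigcup_{i\in I}B_i$ induces a subgraph of maximum degree at most $2w$. It is therefore $m^{-4}$-restricted, as required. So we may assume that there is no such $I$, and hence every $r$-vertex induced subgraph of $J$ contains a member of $\mathcal{F}$.
\\
\\
(2) {\em Every vertex $c\notin B_1\cup\cdots\cup B_\ell$ is mixed on fewer than $2r$ of $B_1\LL B_\ell$.}
\\
\\
Suppose not. Then there are $r$ values of $i$ such that $c$ is mixed on $B_i$, and such that either $c$ has at least $w/2$ non-neighbours in each of these sets $B_i$, or at least $w/2$ neighbours in each. We assume the first, since the second is symmetric. Among these values there is an induced subgraph $F$ of $J$ isomorphic to a member of $\mathcal{F}$. For each $i\in V(F)$ choose a neighbour $i^1\in B_i$ of $c$. Then, for each $i\in V(F)$ in turn, choose a non-neighbour $i^0\in B_i$ of $c$ that forms no wrong pair with any vertex chosen so far. This is possible, because fewer than $2\ell$ vertices have been chosen and each rules out at most $w/(4\ell)$ candidates. These vertices and $c$ induce a lift of $F$, a contradiction. This proves (2).

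\bigskip

By (2) and averaging, there exists $i$ such that at most $2r|G|/\ell=|G|/m$ vertices outside $B_1\cup\cdots\cup B_\ell$ are mixed on $B_i$. Since $\ell w\le|G|/m$, the set $B_i$ satisfies the second bullet of \ref{sparsify}. This proves \ref{lifts}.~\bbox

We recall that {\em substituting} $F_2$ for a vertex $v$ of $F_1$ means replacing $v$ by a copy of $F_2$, each vertex of which has the same neighbours in $F_1\setminus v$ as $v$ had. The argument of Alon, Pach and Solymosi~\cite{aps} works within $\CC$:

\begin{thm}\label{subst}
If $F_1,F_2$ are tame, then so is the graph $F$ obtained by substituting $F_2$ for a vertex $v$ of $F_1$.
\end{thm}
\Proof
Choose an integer $a\ge1$ such that every $F_1$-free or $F_2$-free $J\in\CC$ has a clique or stable set of size at least $|J|^{1/a}$. Let $G\in\CC$ be $F$-free with $n\ge2$ vertices, and let $h=\max(\alpha(G),\omega(G))$, $s=h^a+1$ and $f=|F_1|$. Every $s$-vertex induced subgraph of $G$ contains both $F_1$ and $F_2$. Suppose that $n\ge s^{f+1}$. Then at least $\binom{n}{f}/\binom{s}{f}\ge(n/s)^f$ sets induce copies of $F_1$. So some embedding of $F_1\setminus v$ extends to an embedding of $F_1$ in at least $n/s^f\ge s$ ways. The possible images of $v$ contain a copy of $F_2$, and so $G$ contains $F$, a contradiction. Thus $n<s^{f+1}\le h^{(a+1)(f+1)}$. This proves \ref{subst}.~\bbox

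Substitution gives tame graphs with a Ramsey property; a similar use of it appears in~\cite{hzz}.

\begin{thm}\label{redblue}
Let $F_0$ be tame, and let $h\ge1$. There is a tame graph $F$ such that, however the pairs of vertices of $F$ are coloured red and blue, either some induced copy of $F_0$ in $F$ has all its pairs red, or some $h$ vertices have all their pairs blue.
\end{thm}
\Proof
Write $Q\circ Q'$ for the graph obtained by substituting $Q'$ for every vertex of $Q$. Let $Q^1=Q$ and $Q^q=Q\circ Q^{q-1}$. Every colouring of the vertices of $Q^q$ with $q$ colours has a monochromatic induced copy of $Q$. Indeed, if the last colour occurs in each of the substituted copies of $Q^{q-1}$ we take one vertex of that colour from each, and otherwise we use induction on $q$.

We proceed by induction on $h$. For $h=1$ take $F=F_0$. Let $Q$ satisfy the statement for $h-1$, and let $F=F_0\circ Q^{|F_0|}$, which is tame by \ref{subst}. Given a colouring, try to choose one vertex from each substituted copy of $Q^{|F_0|}$ in turn, keeping all pairs red. If we succeed, we have a red copy of $F_0$. Otherwise there is a copy of $Q^{|F_0|}$ in which each vertex forms a blue pair with some vertex already chosen. Then some induced copy of $Q$ has all its vertices forming blue pairs with the same chosen vertex, and the result follows from the choice of $Q$. This proves \ref{redblue}.~\bbox

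A single lift need not contain the graph we want, because the pairs $u^1v^1$ are uncontrolled. So we lift many times. If those pairs tend to agree with $F$, we can add a vertex with any neighbourhood we like. If they tend to disagree, we can change adjacencies one pair at a time.

\bigskip

\noindent{\bf Proof of \ref{pure}.}\ \
We show by induction on $|H|$ that every non-null graph $H$ is tame. Taking $H\notin\CC$ then gives the result. The one-vertex graph is tame, so let $|H|\ge2$ and $v\in V(H)$. Let $F$ satisfy \ref{redblue} with $F_0=H\setminus v$ and $h=|H|$, and let $V(F)=[f]$. Let $N$ satisfy \ref{unions} with $f,n,q$ replaced by $f+1$, $f^2+1$ and $2^{f^2}$.

Let $\mathcal{F}_0=\{F\}$, and for $j\ge1$ let $\mathcal{F}_j$ be the set of all lifts of members of $\mathcal{F}_{j-1}$. By \ref{lifts}, $\mathcal{F}_N$ is tame. So it suffices to show that every $L\in\mathcal{F}_N$ contains $H$.
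\\
\\
(1) {\em $L$ has distinct vertices $c_1\LL c_N$ and $(i,X)$, for $i\in[f]$ and $X\subseteq[N]$, such that:
\begin{itemize}
\item if $i\ne i'$ and $X\cap X'=\emptyset$, then $(i,X),(i',X')$ are adjacent if and only if $ii'\in E(F)$; and
\item if $j\in X'\setminus X$, then $c_j$ is adjacent to exactly one of $(i,X),(i,X')$.
\end{itemize}}
\noindent
Name the vertices of $F$ by $(i,\emptyset)$. At the $j$th lift, call the apex $c_j$, give each vertex $u^0$ the name of $u$ (if it has one), and call $(i,X)^1$ by the name $(i,X\cup\{j\})$. Both bullets are preserved at each step. For the first, this is because at most one of two disjoint sets contains $j$. For the second, it is because the earlier apexes are now vertices of the form $u^0$. This proves (1).

\bigskip

Colour each pair $(X,X')$ of subsets of $[N]$ with the graph on $[f]$ in which $i<i'$ are adjacent exactly when $(i,X),(i',X')$ are adjacent in $L$. Let $P_i$ and $Z_j$ be the sets given by \ref{unions}, and let $F'$ be the common colour. Suppose that for each $i\in[f]$, $X_i$ is the union of $P_i$ and some of the sets $Z_j$. Then for $i\ne i'$, the adjacency of $(i,X_i),(i',X_{i'})$ is that of $i,i'$ in $F$ if $X_i\cap X_{i'}=\emptyset$, and is that of $i,i'$ in $F'$ otherwise. Colour a pair of vertices of $F$ red if $F,F'$ agree on it, and blue if not.

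Suppose first that some $T\subseteq[f]$ induces a copy of $H\setminus v$ in $F$ with all pairs red. For any choice of $X_i\in\{P_i,P_i\cup Z_1\}$, the vertices $(i,X_i)\;(i\in T)$ induce a copy of $H\setminus v$. Fix $j\in Z_1$. By (1), we can choose each $X_i$ so that $(i,X_i)$ is adjacent to $c_j$ exactly when the corresponding vertex of $H$ is adjacent to $v$. So $L$ contains $H$.

Otherwise, some $T\subseteq[f]$ with $|T|=|H|$ has all pairs blue. Identify $V(H)$ with $T$. To each pair in $T$ on which $H$ and $F$ disagree, allocate a different one of the sets $Z_j$. For $i\in T$, let $X_i$ be the union of $P_i$ and the sets allocated to pairs containing $i$. Then $X_i\cap X_{i'}\ne\emptyset$ exactly when $H,F$ disagree on $ii'$, and in that case $H,F'$ agree on $ii'$. So the vertices $(i,X_i)\;(i\in T)$ induce a copy of $H$. This proves \ref{pure}.~\bbox

\section{The main theorem, and some prime examples}

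\noindent{\bf Proof of \ref{main}.}\ \
If $\CC$ is the class of all graphs there is nothing to prove. Otherwise $\CC$ is not pure, by \ref{pure}, and the result follows from \ref{impure}.~\bbox

Finally, we justify the remark that follows \ref{splitperm}.

\begin{thm}\label{examples}
For every $k\ge1$ there is a prime split permutation graph $H$ such that $H$ and $\overline{H}$ both have minimum degree at least $k$.
\end{thm}
\Proof
Let $K=[4k]$, and let $\pi$ be the permutation of $K$ that adds $2k$ modulo $4k$. Let $H$ consist of the clique $K$ and the stable set $S=\{x_i,y_i:k\le i\le3k\}$, where $p\in K$ is adjacent to $x_i$ if $p\le i$, and to $y_i$ if $\pi(p)\le i$. Each vertex of $S$ has at least $k$ neighbours and at least $k$ non-neighbours in $K$. Each $p\in K$ has at least $4k-1$ neighbours, and is nonadjacent to all of $y_k\LL y_{2k}$ or to all of $x_k\LL x_{2k}$. So the degree condition holds.

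Call a stable set a {\em chain} if the neighbourhoods of its vertices are linearly ordered by inclusion. A split graph whose stable side is the union of two chains is an interval graph. To see this, represent the chains by short disjoint intervals on the two sides of $0$, with larger neighbourhoods nearer to $0$, and represent the clique by intervals containing $0$. In $H$, the set $S$ is the union of two chains. In $\overline{H}$, the set $K$ is the union of the chains $[2k]$ and $K\setminus[2k]$. So $H$ and $\overline{H}$ are both interval graphs, and hence $H$ is a permutation graph~\cite{golumbic}.

Let $M\subseteq V(H)$ with $|M|\ge2$, such that no vertex is mixed on $M$. To prove that $H$ is prime we must show that $M=V(H)$. Distinct vertices of $S$ have distinct neighbourhoods in $K$, and distinct vertices of $K$ have distinct neighbourhoods in $S$. So $M$ meets both $K$ and $S$. It follows that $M$ contains every non-neighbour in $K$ of a vertex in $M\cap S$, and every neighbour in $S$ of a vertex in $M\cap K$. By symmetry we may assume that some $x_i$ belongs to $M$. Then, in turn, $4k\in M$, $y_{2k}\in M$, $[2k]\subseteq M$, $x_{2k}\in M$, $K\subseteq M$ and $S\subseteq M$. This proves \ref{examples}.~\bbox

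\end{document}
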